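\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathcal{Q}_N}

\begin{document}

\title{LEVEL CORRELATIONS OF INDIVIDUAL QUANTUM CHAOTIC MAPS OF FINITE SMOOTHNESS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The conjecture of Bohigas, Giannoni and Schmit (BGS) is proved for almost every member of a family of Anosov maps of the torus with $d\ge3$ degrees of freedom. A smooth symplectic map is composed with a small random Hamiltonian diffeomorphism, whose H\"older regularity is just below $\kappa$, where $\kappa>1$ and $\kappa(\kappa+1)<d$. The perturbation is drawn once, does not depend on $\hbar$, and is quantized by Weyl's rule. With probability one, the level correlations of every order on the scale of the mean spacing converge to those of the circular unitary ensemble, and so do the correlators of ratios of spectral determinants. No ensemble average is taken. Zirnbauer's few-parameter version of the conjecture follows for these maps. The proof relies on the finite smoothness and does not cover $C^\infty$ maps.
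\end{abstract}

\section{Introduction}

According to Bohigas, Giannoni and Schmit \cite{bgs}, the levels of a typical quantized chaotic system are correlated like the eigenvalues of a random matrix. Periodic orbit theory explains this in detail \cite{berry,sr,mhbha}, though not rigorously. Since there are exceptions, such as the cat maps, a mathematical statement has to say which systems are meant.

Zirnbauer \cite{z} proposed such a statement. He multiplied a quantized mixing map by the exponential of a few fixed Hamiltonians with Gaussian coefficients of variance $\sim\hbar^\alpha$, $0<\alpha<1$. He argued that the pair correlation function, averaged over the coefficients, tends to that of the circular unitary ensemble (CUE). His supersymmetric saddle point argument was not offered as a proof, and it gives no information on an individual map.

The rigorous results known to us concern spectral windows that contain many levels. Rudnick \cite{rudnick} obtained the random matrix variance of smooth counting functions for random hyperbolic surfaces of large genus. The closest work is that of Moy \cite{moy}. For the $\hbar$-dependent random perturbations of Anosov systems introduced in \cite{iv}, he proves random matrix fluctuations for most realizations, in energy windows of width at least of order $\hbar/|\log\hbar|$. He also records that the conjecture has not been proved for any individual system.

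We reach the scale of the mean level spacing, for correlations of all orders, and for classical systems that are held fixed as $\hbar\to0$. The word ``typical'' will mean almost every map with respect to an explicit measure (Sect.~\ref{sec:result}). These maps are Anosov when the perturbation is small, and their quantizations have the correct classical limit (Sect.~\ref{sec:classical}).

The main observation is that a Hamiltonian of finite smoothness supplies the regularization that had to be added by hand in \cite{z}. Its Fourier modes of wave number up to $1/\hbar$ are only polynomially small, and their quantizations span all matrices. For a stochastic flow this lets us split off, exactly, a Brownian motion on the unitary group (Sect.~\ref{sec:reg}). Its duration $\tau\sim\hbar^{2\kappa}$ is short, so we need the level density to be uniform on the scale $\tau$. That scale corresponds to times far beyond the Ehrenfest time, and we reach it by spectral averaging over small cells of phase space (Sect.~\ref{sec:density}). The average over the Brownian motion reduces to a double integral (Sect.~\ref{sec:formula}), whose saddle point can be controlled (Sect.~\ref{sec:saddle}). A concentration inequality then removes the average (Sect.~\ref{sec:self}).

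Mixing is not used in the spectral part of the proof, and the unperturbed map may be arbitrary. Thus we show that these chaotic maps obey the conjecture, but not that chaos alone forces them to.

\section{Preliminaries}
\label{sec:prelim}

The phase space is $M=\mathbb R^{2d}/\mathbb Z^{2d}$, with points $x=(q,p)$ and Hamiltonian vector fields $\Xi_F=\partial_pF\cdot\partial_q-\partial_qF\cdot\partial_p$. For $m=(m',m'')\in\mathbb Z^{2d}$ put $e_m(x)=e^{2\pi im\cdot x}$ and $m\wedge l=m''\cdot l'-m'\cdot l''$. Then
\[
\Xi_{e_m}e_l=c_\infty(m,l)\,e_{m+l},\qquad c_\infty(m,l)=-4\pi^2\,m\wedge l .
\]

Let $2\pi\hbar=1/n$ and $N=n^d$. The Hilbert space consists of the functions on $(n^{-1}\mathbb Z/\mathbb Z)^d$, and the Weyl operators are
\[
(T_mv)(q)=e^{2\pi im'\cdot(q+m''/2n)}\,v(q+m''/n).
\]
They satisfy $T_m^*=T_{-m}$ and
\begin{equation}\label{weyl}
T_mT_l=e^{i\pi m\wedge l/n}\,T_{m+l},\qquad
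\frac i\hbar[T_m,T_l]=c_n(m,l)\,T_{m+l},
\end{equation}
with $c_n(m,l)=-4\pi n\sin(\pi\,m\wedge l/n)$. In each component of $m$ they have period $2n$, and period $n$ up to a sign. When $m$ runs through a complete set of residues modulo $n$, they form an orthonormal basis of the matrices for the norm $\|A\|_2=(N^{-1}\Tr A^*A)^{1/2}$.

Weyl quantization is the linear map $\Q:e_m\mapsto T_m$. By periodicity, $\Q(F)$ depends only on the values of $F$ on the grid of mesh $1/2n$, so it is defined for all continuous $F$. Parseval's identity on the grid and the Cauchy--Schwarz inequality give
\begin{equation}\label{hs}
\|\Q(F)\|_2^2\le4^d\times(\text{mean of $|F|^2$ over the grid}).
\end{equation}
We say that unitary operators $U_N$ \emph{quantize} a symplectic map $\chi$ if
\begin{equation}\label{egorov}
\|U_N^*\Q(F)U_N-\Q(F\circ\chi)\|_2\to0\quad\text{for all }F\in C(M).
\end{equation}
By (\ref{hs}) it suffices to check this for $F=e_m$. Products quantize compositions. An Anosov example is the $d$-fold product of the cat map $(q,p)\mapsto(q+2p,2q+5p)$, with the tensor power of its usual quantization.

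Let $\nu<1/2$ and $\frac12n^{-\nu}\le\ell\le1$. We say that $F$ \emph{varies on the scale} $\ell$ if $|\partial^\alpha F|\le C_\alpha\ell^{-|\alpha|}$ for all $\alpha$. For two such functions one has, in operator norm,
\begin{equation}\label{calculus}
\begin{gathered}
\|\Q(F)\|\le C,\qquad\|[\Q(F),\Q(F')]\|\le C\hbar\ell^{-2},\\
\|\Q(F)\Q(F')\|=O(N^{-\infty})\quad\text{if the supports are disjoint.}
\end{gathered}
\end{equation}
These are standard facts on $\mathbb R^d$ \cite[Ch.~4]{zworski}. They pass to the torus, as does Egorov's theorem for smooth Hamiltonians, because $\Q(F)$ is a fibre of the Weyl operator on $L^2(\mathbb R^d)$ \cite{bdb}.

Throughout, $N$ is large. Constants may depend on all fixed data, but not on $N$ or on the unitary matrices involved.

\section{BGS conjecture for individual maps}
\label{sec:result}

Fix an amplitude $0<\delta\le1$ and an exponent $\kappa$ with
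\begin{equation}\label{kappa}
\kappa>1,\qquad\kappa(\kappa+1)<d .
\end{equation}
This is possible for every $d\ge3$. The perturbation consists of two independent factors.

\emph{A stochastic flow.} Let $\beta_m=\bar\beta_{-m}$ be jointly Gaussian Brownian motions with $\E\beta_m(t)\bar\beta_l(t)=t\delta_{ml}$, and let $\sigma_m=\delta(1+|m|)^{-d-1-\kappa}$. Consider the equations of Hamilton and Schr\"odinger, in Stratonovich form:
\begin{equation}\label{sde}
dx=\sum_m\sigma_m\Xi_{e_m}(x)\circ d\beta_m,\qquad
dV=-\frac i\hbar\sum_m\sigma_mT_mV\circ d\beta_m,\quad V(0)=1 .
\end{equation}
We write $\phi_V$ for the time-one map of the first, and $V_N=V(1)$. The idea of composing a map with a stochastic Hamiltonian flow is attributed in \cite{z} to Zelditch.

\emph{Local twists on all dyadic scales.} Choose a real $\psi\in C_c^\infty((-1,1)^{2d})$ whose integer translates sum to one. For $j\ge2$ and $\mu\in(\mathbb Z/2^j\mathbb Z)^{2d}$, let $\psi_{j\mu}$ be the function $\psi(2^jx-\mu)$ on $M$. Take independent $g_{j\mu}$, uniform on $[-1,1]$. For each parity class $c\in\{0,1\}^{2d}$ put
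\[
F_{jc}=\delta\,2^{-j(1+\kappa)}\sum_{\mu\equiv c\bmod2}g_{j\mu}\psi_{j\mu}.
\]
The terms of this sum have disjoint supports. List the $F_{jc}$ as $F_1,F_2,\dots$ in order of increasing $j$, and set
\[
\phi_D=\cdots\circ\exp\Xi_{F_2}\circ\exp\Xi_{F_1},\qquad
D_N=\cdots e^{-i\Q(F_2)/\hbar}\,e^{-i\Q(F_1)/\hbar}.
\]
The second product converges for each $N$, by (\ref{hs}).

Let $\chi$ be a smooth symplectic map, quantized by $U_N$. Our objects are
\[
\tilde\chi=\phi_V\circ\phi_D\circ\chi,\qquad W_N=V_ND_NU_N .
\]
The same sample $(\beta,g)$ is used for every $N$. It determines one periodically driven classical system, of which $W_N$ is the Floquet operator.

\begin{theorem}\label{thm:classical}
Almost surely, $\tilde\chi$ is a symplectic diffeomorphism of class $C^{\kappa'}$ for all $\kappa'<\kappa$, and $W_N$ quantizes it. As $\delta\to0$, $\tilde\chi$ tends to $\chi$ in $C^{\kappa'}$ in probability. If $\chi$ is Anosov, the probability that $\tilde\chi$ is Anosov and mixing tends to one.
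\end{theorem}

Let $W$ be unitary with eigenvalues $e^{i\theta_j}$. By a \emph{statistic} we mean a spectral average
\[
S(W)=\int_0^{2\pi}s_\theta(W)\,\frac{d\theta}{2\pi}
\]
of one of two kinds. The first tests the $k$-level correlation function against $f\in C_c^\infty(\mathbb R^k)$:
\begin{equation}\label{kind1}
s_\theta=\sum_{j_1,\dots,j_k\text{ distinct}}
f\Big(\tfrac N{2\pi}(\theta_{j_1}-\theta),\dots,\tfrac N{2\pi}(\theta_{j_k}-\theta)\Big).
\end{equation}
Differences of angles are taken in $(-\pi,\pi]$. The CUE limit is
\[
S^\infty=\int_{\mathbb R^k}f(t)\,\Det\Big[\frac{\sin\pi(t_r-t_s)}{\pi(t_r-t_s)}\Big]_{r,s=1}^k\,dt .
\]
The second kind is a correlator of determinants, with $a,b\in\mathbb C^k$ and $\im b_r\ne0$:
\begin{equation}\label{kind2}
s_\theta=\rho_\theta(a,b)=\prod_{r=1}^k\frac{\Det(e^{i\theta+ia_r/N}-W)}{\Det(e^{i\theta+ib_r/N}-W)} .
\end{equation}
Its CUE limit, whose apparent singularities are removable, is
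\[
S^\infty=\frac{\Det[\Phi^\infty(a_r,b_s)/(a_r-b_s)]}{\Det[1/(a_r-b_s)]},\qquad
\Phi^\infty(a,b)=\begin{cases}1,&\im b>0,\\e^{i(a-b)},&\im b<0.\end{cases}
\]

\begin{theorem}\label{thm:main}
There is $\gamma=\gamma(d,\kappa)>0$ such that, for every statistic $S$,
\[
\mathbb P\big(|S(V_ND_NU)-S^\infty|>N^{-\gamma}\big)=O(N^{-\infty})
\]
uniformly in $U\in{\rm U}(N)$. In particular, almost surely
\[
S(W_N)=S^\infty+O(N^{-\gamma}).
\]
\end{theorem}

Using a countable dense set of test functions, one obtains a single event of probability one on which all correlation functions converge vaguely. Hence every smooth quantized Anosov map of $M$ is a $C^{\kappa'}$ limit of Anosov maps that, quantized as above, obey the BGS conjecture. For $d=3$ one may take $\kappa=1.3$. Maps of class $C^r$ are obtained when $d>r(r+1)$.

To compare with \cite{z}, take $k=2$, $a=-(c_{+1},c_{-1})$ and $b=-(c_{+0},c_{-0})$ in (\ref{kind2}), with $\im c_{+0}>0>\im c_{-0}$. The correlator $\Omega$ of that paper is then $e^{i(c_{+1}-c_{+0})}S$. Evaluating the $2\times2$ determinants gives
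\begin{equation}\label{zlimit}
\Omega\to1-\frac{(c_{+0}-c_{+1})(c_{-0}-c_{-1})}{(c_{+0}-c_{-0})(c_{+1}-c_{-1})}\big(1-e^{i(c_{+1}-c_{-1})}\big).
\end{equation}
The case $k=2$ of (\ref{kind1}) gives, for the two-level function of \cite{z} and in the sense of distributions,
\begin{equation}\label{rlimit}
R_2(2\pi t/N)\to\delta(t)-\frac{\sin^2\pi t}{(\pi t)^2}.
\end{equation}
These are the two limits conjectured there for an ensemble average. They also hold on average, and in fact uniformly over the ensemble.

\begin{corollary}\label{cor}
Let $X_1,\dots,X_s$ be the quantizations of fixed smooth real functions, and put $W_N(\xi)=\exp(i\sum_r\xi_rX_r/\hbar)\,W_N$. For every statistic, almost surely
\[
\sup_{|\xi|\le N}|S(W_N(\xi))-S^\infty|=O(N^{-\gamma}).
\]
Moreover, (\ref{zlimit}) and (\ref{rlimit}) hold almost surely for the average over centred Gaussian $\xi_r$ of bounded variance, for instance of variance ${\rm const}\times\hbar^\alpha$.
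\end{corollary}

\section{Classical limit}
\label{sec:classical}

This section proves Theorem~\ref{thm:classical} and is not used afterwards. Let $1<\kappa'<\kappa$, with $\kappa'$ not an integer.

\emph{Regularity.} The bounds $\|F_{jc}\|_{C^{1+\kappa'}}\le C\delta2^{-j(\kappa-\kappa')}$ are summable. So $\phi_D$ is generated by a time-dependent Hamiltonian field whose $C^{\kappa'}$ norm has time integral $O(\delta)$. It is therefore a symplectic $C^{\kappa'}$ diffeomorphism within $O(\delta)$ of the identity.

Next, $\sum_m\sigma_m^2\|\Xi_{e_m}\|_{C^{\kappa'}}^2<\infty$. The field $\Xi_{e_m}$ is constant along its own direction, so the It\^o and Stratonovich forms of the classical equation agree. By Kunita's theorem \cite[Thm.~4.6.5]{kunita}, this summability yields a flow of diffeomorphisms that is continuous in time in every H\"older norm of order below $\kappa'$. The flow is symplectic by It\^o's formula. Indeed, the matrices $\nabla\Xi_{e_{\pm m}}$ are infinitesimally symplectic, and the second order term vanishes because they have the same one-dimensional range. By Brownian scaling, $\phi_V$ has the law of the flow of amplitude one at time $\delta^2$. It thus tends to the identity in probability as $\delta\to0$.

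The Anosov property is $C^1$-open. A volume preserving Anosov diffeomorphism of a connected compact manifold is mixing if its derivative is H\"older continuous \cite{anosov,bp}. It remains to verify (\ref{egorov}).

\emph{The twists.} By (\ref{weyl}), $[\Q(F),T_l]$ is the quantization of
\[
e_l(x)\,\big(F(x+u)-F(x-u)\big),\qquad u=(-l'',l')/2n .
\]
Hence $\|[\Q(F),T_l]\|_2\le C\hbar|l|\,\|\nabla F\|_\infty$. Omitting the factors with $j>J$ therefore changes $D_N^*T_lD_N$ by $O(2^{-J\kappa})$ in $\|\cdot\|_2$, uniformly in $N$. It changes $e_l\circ\phi_D$ by $O(2^{-J\kappa})$ in the supremum norm. Apply Egorov's theorem to the remaining finite product, and let $J\to\infty$.

\emph{The flow.} Let $v_0$ be a normalized smooth bump of width $n^{-1/2}$ at $q=0$. For $x=(-m'',m')/n$ put $v_x=T_mv_0$. Then $\|(T_l-e_l(x))v_x\|=O(n^{-1/2})$ for each fixed $l$. Since the $T_m$ act irreducibly, $\|A\|_2^2$ is the mean of $\|Av_x\|^2$ over the $N^2$ points $x$. Approximation by trigonometric polynomials and (\ref{hs}) now give
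\begin{equation}\label{packet}
\operatorname{mean}_x\|(\Q(F)-F(x))v_x\|^2\to0\quad\text{for all }F\in C(M).
\end{equation}
Let $x_t$ be the classical trajectory from $x$, and put
\[
Y_m(t)=\big(V(t)^*T_mV(t)-e_m(x_t)\big)v_x,\qquad
y^2=\frac1n+\sum_{|l|=1}\|Y_l\|^2 .
\]
The product rule in (\ref{weyl}) implies $\|Y_{m+l}\|\le\|Y_m\|+\|Y_l\|+\pi|m\wedge l|/n$. Since also $\|Y_m\|\le2$,
\[
\|Y_m\|\le C|m|y+\min(2,C|m|^2/n)\le C'|m|y .
\]
With $c_n=c_n(m,l)$ and $c_\infty=c_\infty(m,l)$, It\^o's formula reads
\begin{align*}
dY_l={}&\sum_m\sigma_m\big(c_nY_{m+l}+(c_n-c_\infty)e_{m+l}(x_t)v_x\big)\,d\beta_m\\
&-\frac12\sum_m\sigma_m^2\big(c_n^2Y_l+(c_n^2-c_\infty^2)e_l(x_t)v_x\big)\,dt .
\end{align*}
For $|l|=1$ we have $|c_n|\le|c_\infty|\le C|m|$ and $|c_n-c_\infty|\le C|m|^2/n$. The two brackets thus have norms at most $C|m|^2y$ and $C|m|^3y$. Because $\kappa>1$, the sum $\sum\sigma_m^2|m|^4$ is finite. The Burkholder and Gronwall inequalities give
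\[
\E\,y(1)^4\le Cy(0)^4\le C'n^{-2}.
\]
This is summable in $n$. So almost surely $\operatorname{mean}_x\|Y_m(1)\|^2\to0$ for all $m$. Together with (\ref{packet}) for $F=e_m\circ\phi_V$, this proves (\ref{egorov}). \qed

\section{Regularization by the short waves}
\label{sec:reg}

Let $\{A_\alpha\}$ be a basis of the Hermitian matrices that is orthonormal for $\Tr AA'$. For functions on ${\rm U}(N)$ put $L_\alpha S(W)=\frac d{dt}S(e^{itA_\alpha}W)|_{t=0}$. The Laplacian $\Delta=\sum L_\alpha^2$ is independent of the basis and commutes with every $L_\alpha$. Let $B_t$ be the Brownian motion with generator $\Delta/2N$ and $B_0=1$.

Nonnenmacher and Zirnbauer \cite{nz} imposed an average over $B_t$ in their study of a product of two determinants, and noted that it does not distinguish chaotic from integrable maps. In our setting this average is already contained in the classical randomness. The following is a multiplicative version of the familiar device of splitting a GUE matrix off a correlated Gaussian matrix \cite{aek}.

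\begin{lemma}\label{lem:split}
$V_N$ has the law of $B_\tau V'$, where $V'$ is unitary and independent of $B_\tau$, and $\tau\asymp n^{-2\kappa}$.
\end{lemma}

\begin{proof}
The process $V$ is driven by the Hermitian Brownian motion $H(t)=\hbar^{-1}\sum\sigma_m\beta_m(t)T_m$. Let $\sigma_*$ be the least value of $\sigma_m$ in the box $-n/2<m_i\le n/2$. The $T_m$ in this box form an orthogonal basis. So for Hermitian $A$,
\[
\E\,(\Tr AH(1))^2=\hbar^{-2}\sum_m\sigma_m^2\,|\Tr AT_m|^2\ge\hbar^{-2}\sigma_*^2\,N\Tr A^2 .
\]
Put $\tau=(N\sigma_*/\hbar)^2\asymp n^{-2\kappa}$. Choose the $A_\alpha$ to diagonalize the covariance. Its eigenvalues satisfy $\lambda_\alpha\ge\tau/N$, and the generator of $V$ is
\[
\frac12\sum_\alpha\lambda_\alpha L_\alpha^2=\frac\tau{2N}\Delta+\frac12\sum_\alpha\Big(\lambda_\alpha-\frac\tau N\Big)L_\alpha^2 .
\]
Each term generates a convolution semigroup of probability measures, and the two terms commute. The law at time one is therefore the convolution of the two laws.
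\end{proof}

By (\ref{kappa}) we have $2\kappa<d$. So both $\tau$ and $(N\tau)^{-1}$ decay as powers of $N$.

\section{Density of levels}
\label{sec:density}

Call a unitary matrix with eigenvalues $u_j$ \emph{$\varepsilon$-flat} if
\[
G(z):=\frac1N\sum_j\frac z{u_j-z}\quad\text{satisfies}\quad|G(z)|\le\varepsilon\quad\text{for }|z|\le e^{-\tau/8}.
\]

\begin{proposition}\label{prop:flat}
There is $\gamma_0=\gamma_0(d,\kappa)>0$ such that $D_NU$ is $N^{-\gamma_0/2}$-flat with probability $1-O(N^{-\infty})$, uniformly in $U\in{\rm U}(N)$.
\end{proposition}

The proof uses the spectral averaging formula of Birman and Solomyak \cite{bs}. The decoupling by rank is modelled on Combes, Germinet and Klein \cite{cgk}, and the exponential moment estimate on Ghosh and Goldstein \cite{gg}.

\begin{proof}
By (\ref{kappa}) we can choose $\nu$ with $\kappa/d<\nu<1/(1+\kappa)$. In particular $\nu<1/2$. Take the $j$ for which $\ell=2^{-j}\in(\frac12n^{-\nu},n^{-\nu}]$, and put
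\[
\Lambda=\delta\ell^{1+\kappa}/\hbar,\qquad R=N\ell^{2d}.
\]
There are $N/R$ cells $\mu$ on this scale. For $\gamma_0$ small enough and $\varepsilon_0=N^{-\gamma_0}$,
\begin{equation}\label{small}
\Lambda^{-1}+\ell^{\kappa-1}+\ell^{2d}/\tau\le\varepsilon_0^3 .
\end{equation}
Condition on the variables of all other scales, and write $g_\mu=g_{j\mu}$. Up to conjugation, $D_NU$ equals
\[
W=\Big(\prod_ce^{-iH_c}\Big)U',\qquad H_c=\Lambda\sum_{\mu\equiv c}g_\mu\Psi_\mu,\qquad\Psi_\mu=\Q(\psi_{j\mu}),
\]
with a fixed unitary $U'$. Note that $\sum_\mu\Psi_\mu=1$.

\emph{Step 1: the influence of one cell.} Take a real bump that varies on the scale $\ell$, has support of diameter $O(\ell)$, and equals one near the support of $\psi_{j\mu}$. Let $\Psi'$ be its quantization, and $\Pi$ the spectral projector of $\Psi'$ on $[\frac12,\infty)$. By (\ref{hs}), $\Pi$ has rank at most $4\Tr\Psi'^2\le CR$. By (\ref{calculus}), $\Psi_\mu(1-\Psi')=O(N^{-\infty})$. Since $1-\Psi'\ge\frac12$ on the range of $1-\Pi$, it follows that
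\[
\Psi_\mu=\Pi\Psi_\mu\Pi+O(N^{-\infty}).
\]
In particular $\Tr\Psi_\mu=O(R)$. Also, $\Psi_\mu$ commutes with the other terms of its $H_c$ up to $O(N^{-\infty})$, since their supports are disjoint.

Let $W^\mu$ be $W$ with $g_\mu$ set to zero. By the above, $W$ lies within $O(N^{-\infty})$ of a unitary matrix that differs from $W^\mu$ in rank at most $CR$. By interlacing, such a change alters the number of eigenvalues in any arc by at most $CR$. Thus, for a smooth function $h$ of the angle,
\begin{equation}\label{rank}
|\Tr h(W)-\Tr h(W^\mu)|\le CR\,\|h'\|_{L^1}+O(N^{-\infty})\|h'\|_\infty .
\end{equation}

\emph{Step 2: a decomposition of the density.} Duhamel's formula gives $\partial W/\partial g_\mu=-i\Lambda\tilde\Psi_\mu W$, with $\tilde\Psi_\mu=\mathcal A_c(\Psi_\mu)$ for $\mu\equiv c$. Here $\mathcal A_c$ is conjugation by $e^{-itH_c}$, averaged over $t\in[0,1]$, followed by conjugation by the factors to the left of $e^{-iH_c}$. It preserves traces, does not increase norms, and depends on $\mu$ only through $c$. Moreover $\|\mathcal A_c(A)-A\|\le\sum_{c'}\|[H_{c'},A]\|$. Summing first within each class and using (\ref{calculus}), we get, for all choices of signs,
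\[
\Big\|\sum_\mu\pm\tilde\Psi_\mu\Big\|\le C,\qquad
\Big\|\sum_\mu\tilde\Psi_\mu-1\Big\|\le C\Lambda\hbar\ell^{-2}\le C\ell^{\kappa-1}.
\]
Fix $z$ with $|z|=e^{-\tau/16}$, and let $P(\vartheta)=1+2\re\frac z{e^{i\vartheta}-z}$ be the Poisson kernel. Put
\[
X=\Tr P(W)=N(1+2\re G(z)),\qquad X_\mu=\Tr\tilde\Psi_\mu P(W).
\]
Because $P(W)\ge0$,
\begin{equation}\label{sum}
\sum_\mu|X_\mu|\le CX,\qquad\sum_\mu X_\mu=(1+O(\varepsilon_0))X .
\end{equation}

\emph{Step 3: spectral averaging.} Let $h$ be a periodic primitive of $P-1$. Then $\|h'\|_{L^1}\le4\pi$ and
\[
\partial_{g_\mu}\Tr h(W)=-\Lambda\,(X_\mu-\Tr\Psi_\mu).
\]
Integrate over $g_\mu\in[-1,1]$ and apply (\ref{rank}) at the end points. The average over $g_\mu$ alone is found to be
\begin{equation}\label{average}
\E_\mu X_\mu=\Tr\Psi_\mu+O(R/\Lambda).
\end{equation}

\emph{Step 4: concentration.} The variable $X^\mu=\Tr P(W^\mu)$ does not depend on $g_\mu$, and $|X-X^\mu|\le CR/\tau$ by (\ref{rank}). For $|\lambda|\le\lambda_0:=\varepsilon_0\tau/R$ we therefore have $e^{\lambda X^\mu}=(1+O(\varepsilon_0))e^{\lambda X}$. Replace $e^{\lambda X}$ by $e^{\lambda X^\mu}$, use (\ref{average}), and undo the replacement:
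\[
\E\,X_\mu e^{\lambda X}=\big(\Tr\Psi_\mu+O(\varepsilon_0R)\big)\,\E\,e^{\lambda X}+O(\varepsilon_0)\,\E\,|X_\mu|e^{\lambda X}.
\]
Summation over $\mu$ with (\ref{sum}) gives
\[
\Big|\frac d{d\lambda}\log\E\,e^{\lambda(X-N)}\Big|\le C\varepsilon_0N .
\]
By Markov's inequality at $\lambda=\pm\lambda_0$, and by (\ref{small}),
\[
\mathbb P\big(|X-N|>(C+1)\varepsilon_0N\big)\le2\exp(-\varepsilon_0^2\tau\ell^{-2d})\le2e^{-1/\varepsilon_0}.
\]

Apply this at $N^3$ equidistant points of the circle of radius $r=e^{-\tau/16}$, on which $|G'|\le CN^2$. Outside an event of probability $O(N^{-\infty})$, we obtain $|\re G|\le C\varepsilon_0$ on the circle and hence inside it. The gradient estimate for harmonic functions gives $|G'(z)|\le C\varepsilon_0/(r-|z|)$. Since $G(0)=0$, we conclude that $|G|\le C\varepsilon_0\log N$ for $|z|\le e^{-\tau/8}$.
\end{proof}

\section{Exact formula for ratios of determinants}
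\label{sec:formula}

Phase space plays no further role, and $x,y$ now denote complex numbers. This section and the next establish the following.

\begin{proposition}\label{prop:bm}
Let $1/N\le\tau\le1$, and let $U$ be $\varepsilon$-flat with $\varepsilon\le1/32$. For both kinds of statistic, uniformly in $\theta$,
\[
\E\,s_\theta(B_\tau U)=S^\infty+O(\varepsilon_1),\qquad\varepsilon_1=\varepsilon+(N\tau)^{-1/2}.
\]
\end{proposition}

For Hermitian matrices, sine kernel limits of this type are well known \cite{joh,lsy,cnv}. The algebraic structure that we use is known too. See \cite{ps,klzf} for the eigenvalue process on the circle, \cite{bos,asw} for the reduction to a single ratio, and \cite{guhr} for moving the heat flow to the spectral parameters. We derive the formulas in the form needed.

By continuity we may assume that the eigenvalues $u_j=e^{i\vartheta_j}$ of $U$ are distinct, at the cost of doubling $\varepsilon$. Put $l_0=(N-1)/2$, and define an operator on functions on the circle by
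\[
\mathcal Gu^l=e^{-\tau(l-l_0)^2/2N}u^l\qquad(l\in\mathbb Z).
\]
Let $\mathcal V=\Det[u_j^l]$, with $0\le l<N$. The characters of ${\rm U}(N)$ are $\Det[u_j^{l_i}]/\mathcal V$. They are eigenfunctions of $-\Delta$, with eigenvalues $\sum_i(l_i-l_0)^2$ minus a constant. Hence, for every smooth class function $S$,
\begin{equation}\label{heat}
\E\,S(B_\tau U)=\frac{\mathcal G^{\otimes N}(\mathcal VS)}{\mathcal G^{\otimes N}\mathcal V}(u_1,\dots,u_N).
\end{equation}

Let $\mathcal P$ be the space of polynomials of degree less than $N$, and let $\mathcal I$ be Lagrange interpolation at the $u_j$. Then $\mathcal K=\mathcal G^{-1}\mathcal I\mathcal G$ is a projection onto $\mathcal P$. It has a smooth kernel $K(x,y)$ with respect to normalized arc length. For $S=\prod_j(1+h(u_j))$, formula (\ref{heat}) gives
\[
\E\,S(B_\tau U)=\frac{\Det[\mathcal G((1+h)u^l)(u_j)]}{\Det[(\mathcal Gu^l)(u_j)]}=\Det_{\mathcal P}(1+\mathcal Kh).
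\]
So the eigenvalues of $B_\tau U$ form a determinantal process with kernel $K$.

Write $Z_W(x)=\Det(x-W)$ and $h_y(u)=1/(u-y)$, for $|y|\ne1$. We have
\begin{equation}\label{interp}
h_y(x)-\mathcal Ih_y(x)=\frac{Z_U(x)}{Z_U(y)\,(x-y)},
\end{equation}
because $(1-Z_U(x)/Z_U(y))/(x-y)$ belongs to $\mathcal P$ and agrees with $h_y$ at the nodes. Taking a Schur complement, we deduce
\[
\Det\begin{pmatrix}[u_j^l]&[h_{y_s}(u_j)]\\ [x_r^l]&[h_{y_s}(x_r)]\end{pmatrix}
=\mathcal V\,\Det\Big[\frac1{x_r-y_s}\Big]\prod_{r=1}^k\frac{Z_U(x_r)}{Z_U(y_r)} .
\]
On the left side $\mathcal G^{\otimes N}$ acts row by row, and the new Schur complement has entries $(h_{y_s}-\mathcal Kh_{y_s})(x_r)$. Put $W=B_\tau U$ and $\Phi(x,y)=\E\,Z_W(x)/Z_W(y)$. The case $k=1$ and the general case give, respectively,
\begin{gather}
\frac{\Phi(x,y)-1}{x-y}=-\mathcal Kh_y(x),\label{phi}\\
\Det\Big[\frac1{x_r-y_s}\Big]\ \E\prod_{r=1}^k\frac{Z_W(x_r)}{Z_W(y_r)}=\Det\Big[\frac{\Phi(x_r,y_s)}{x_r-y_s}\Big].\label{giambelli}
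\end{gather}
The right side of (\ref{phi}) is a Cauchy integral in $y$. Its jump across the unit circle recovers the kernel:
\begin{equation}\label{jump}
K(x,y)=y\,\frac{\Phi_{\rm out}(x,y)-\Phi_{\rm in}(x,y)}{x-y}\qquad(|y|=1).
\end{equation}

It remains to compute $\Phi$. Let $s,t$ be independent centred Gaussians of variance $\tau/N$. Checking on monomials, one finds
\[
\mathcal Gh_y=\E\,e^{i(l_0+1)s}\,h_{ye^{is}},\qquad
\mathcal G^{-1}h(x)=\E\,e^{l_0t}\,h(xe^{-t})\quad(h\in\mathcal P).
\]
Insert these and (\ref{interp}) into (\ref{phi}). Set $x=e^{i\eta}$, $y=e^{i\zeta}$ and $\Theta(\eta)=\prod_j\sin\frac{\eta-\vartheta_j}2$. The exponential prefactors cancel, and the result is
\begin{equation}\label{dual}
J:=e^{-iN(\eta-\zeta)/2}\,\frac{\Phi(x,y)-1}{2\sin\frac{\eta-\zeta}2}=\E\,(J_1-J_2)(\eta+it,\zeta+s),
\end{equation}
where
\[
J_1(\eta,\zeta)=\frac{\Theta(\eta)/\Theta(\zeta)}{2\sin\frac{\eta-\zeta}2},\qquad
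J_2(\eta,\zeta)=\frac{e^{-iN(\eta-\zeta)/2}}{2\sin\frac{\eta-\zeta}2}.
\]

\section{Saddle point estimate}
\label{sec:saddle}

Let $\eta=\theta+a/N$ and $\zeta=\theta+b/N$, with $a,b$ bounded and $\im b>0$. We show that $|J|\le CN\varepsilon_1$, uniformly as $\im b\to0$. Put
\begin{gather*}
E(\eta',\zeta')=\exp\frac N{2\tau}\big((\eta'-\eta)^2-(\zeta'-\zeta)^2\big),\\
I_r(w)=\frac N{2\pi\tau}\iint_{\mathbb R^2}(EJ_r)(w+it,w+s)\,ds\,dt\qquad(r=1,2).
\end{gather*}
The difference $J_1-J_2$ is entire and of exponential type in its first argument. It is holomorphic and $4\pi$-periodic in the second on the upper half plane. Shifting both contours in (\ref{dual}) gives
\[
J=I_1(w)-I_2(w)\qquad\text{for every $w$ with }\im w>0 .
\]
The two integrals converge separately, since $|\sin\frac{it-s}2|^{-1}\le C/{\rm dist}(s-it,2\pi\mathbb Z)$ is locally integrable in the plane. The same bound shows that, for every real $t_0$,
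\begin{equation}\label{gauss}
\frac N\tau\iint\frac{e^{-cN(s^2+(t-t_0)^2)/\tau}}{|\sin\frac{it-s}2|}\,ds\,dt\le C\sqrt{N/\tau}.
\end{equation}

\emph{The first integral.} Let $\Sigma(w)=\frac N{2\tau}(w-\theta)^2+\log\Theta(w)$ and $w_0=\theta+i\tau/2$. In the upper half plane,
\[
\Sigma'(w)=\frac N\tau(w-w_0)-iN\,G(e^{iw}).
\]
Recall that $|G(e^{iw})|\le\varepsilon\le1/16$ for $\im w\ge\tau/8$. By Brouwer's theorem, $\Sigma'$ has a zero $w_*$ with $|w_*-w_0|\le\varepsilon\tau$. By Cauchy's estimate, $\re\Sigma''\ge N/2\tau$ for $\im w\ge\tau/4$. On the horizontal contour this gives
\begin{equation}\label{horizontal}
\re\Sigma(w_*+s)\ge\re\Sigma(w_*)+Ns^2/4\tau .
\end{equation}

The vertical contour crosses the real axis, where flatness tells us nothing. There we use a monotonicity property as in \cite{biane}. The function $h(v)=\re\Sigma(\re w_*+iv)$ is even, and
\[
\frac{h'(v)}v=-\frac N\tau+\sum_{\Theta(\lambda)=0}\frac1{(\re w_*-\lambda)^2+v^2}.
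\]
The right side decreases for $v>0$ and vanishes at $v_*=\im w_*\in[\frac7{16}\tau,\frac9{16}\tau]$. So $h$ increases on $(0,v_*)$. For $v\ge\tau/4$, the bound on $\Sigma''$ gives $h(v)\le h(v_*)-N(v-v_*)^2/4\tau$. For $0\le v\le\tau/4$ we use $h(v)\le h(\tau/4)$. Altogether,
\begin{equation}\label{vertical}
h(v)\le h(v_*)-N(|v|-v_*)^2/25\tau\qquad\text{for all real }v .
\end{equation}

On our contours, replacing $\eta$ and $\zeta$ by $\theta$ changes $|E|$ by a factor at most $Ce^{C(|s|+|t|)/\tau}$. The Gaussians absorb this factor because $N\tau\ge1$. Now (\ref{horizontal}), (\ref{vertical}) and (\ref{gauss}), with $t_0=0$ and $t_0=-2v_*$, yield
\[
|I_1(w_*)|\le C\sqrt{N/\tau}.
\]

\emph{The second integral.} Here the exponent is exactly quadratic, with saddle point $w_0$. So (\ref{gauss}) gives $|I_2(w_0)|\le C\sqrt{N/\tau}$. To move from $w_0$ to $w_*$, observe that
\[
\partial_wE(w+it,w+s)=(\partial_s-i\partial_t)E(w+it,w+s).
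\]
The factor $J_2(w+it,w+s)$ is independent of $w$. It is meromorphic in $u=it-s$, with residues $\pm1$ at $2\pi\mathbb Z$. Integrate by parts, using $\partial_s-i\partial_t=-2\partial_{\bar u}$ and $\partial_{\bar u}u^{-1}=\pi\delta(u)$:
\[
I_2'(w)=\frac N\tau\sum_{l\in\mathbb Z}\pm E(w,w+2\pi l).
\]
For $|w-\theta|\le\tau$ the $l$-th term is $O(e^{-cl^2})$. Hence $|I_2(w_*)-I_2(w_0)|\le CN\varepsilon$, and the bound on $J$ is proved.

\emph{Proof of Proposition~\ref{prop:bm}.} The function $e^{-iN(\eta-\zeta)/2}\Phi$ is an average of ratios of products of sines. It is therefore conjugated when $\eta$ and $\zeta$ are, which takes care of $\im b<0$. For either sign of $\im b$ we obtain
\begin{equation}\label{key}
|\Phi(x,y)-\Phi^\infty(a,b)|\le C\varepsilon_1|a-b| .
\end{equation}
For real $a,b$, formula (\ref{jump}) now gives
\[
\frac1NK(x,y)=e^{i(a-b)/2}\,\frac{\sin\frac12(a-b)}{\frac12(a-b)}+O(\varepsilon_1).
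\]
The phase factor drops out of determinants. This settles the first kind of statistic.

For the second kind, insert (\ref{key}) into (\ref{giambelli}). This proves the claim, locally uniformly, when the $2k$ numbers $a_r,b_r$ are distinct. In general, surround these numbers by $2k$ small, pairwise disjoint circles, and apply Cauchy's formula. \qed

\section{Self-averaging}
\label{sec:self}

For a smooth class function $S$ we have $|\nabla S|^2:=\sum_\alpha|L_\alpha S|^2=\sum_j|\partial S/\partial\theta_j|^2$. With norms taken in the law of $B_\tau U$, the following standard inequality holds for $p\ge2$:
\begin{equation}\label{poincare}
\|S-\E S\|_{L^p}\le C_p\sqrt{\tau/N}\;\big\||\nabla S|\big\|_{L^p}.
\end{equation}
Indeed, put $S_t=e^{(\tau-t)\Delta/2N}S$. The martingale $S_t(B_tU)$ has quadratic variation $N^{-1}\int_0^\tau|\nabla S_t|^2dt$. Since $\Delta$ commutes with the $L_\alpha$, we have $|\nabla S_t|\le e^{(\tau-t)\Delta/2N}|\nabla S|$. The inequalities of Burkholder, Minkowski and Jensen then give (\ref{poincare}).

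Let $U$ be as in Proposition~\ref{prop:bm}. We claim that both kinds of statistic satisfy
\begin{equation}\label{gradient}
\Big|\frac{\partial s_\theta}{\partial\theta_j}\Big|\le\frac{CN}{1+N^2(\theta_j-\theta)^2}\;m_\theta,\qquad\sup_\theta\E\,m_\theta^p\le C_p\quad\text{for all }p .
\end{equation}

For (\ref{kind1}), let $m_\theta$ be the $(k-1)$-th power of the number of eigenphases within $C/N$ of $\theta$. The factorial moments of this number are bounded by Proposition~\ref{prop:bm}.

For (\ref{kind2}), take $m_\theta=|\rho_\theta(\tilde a,b)|$, where $\tilde a_r=\re a_r-i(1+|\im a_r|)$. Let $x_r,\tilde x_r,y_r$ be the points that correspond to $a_r,\tilde a_r,b_r$. For $|u|=1$ one has
\[
|x_r-u|\le|\tilde x_r-u|,\qquad|y_r-u|\le C|\tilde x_r-u| .
\]
The eigenvalue $e^{i\theta_j}$ contributes to $\rho_\theta$ the factor $\prod_r\big(1+\frac{x_r-y_r}{y_r-e^{i\theta_j}}\big)$. Its derivative is bounded by the fraction in (\ref{gradient}), and the other eigenvalues together contribute at most $Cm_\theta$. Finally, $\overline{\rho_\theta(a,b)}$ is a constant multiple of $\rho_\theta(\bar a,\bar b)$. So the even powers of $m_\theta$ are constant multiples of expressions (\ref{kind2}), and Proposition~\ref{prop:bm} bounds their expectations. This proves (\ref{gradient}).

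H\"older's inequality in $\theta$ gives $|\partial S/\partial\theta_j|\le CN^{1/p}(\int m_\theta^p\,d\theta)^{1/p}$. By (\ref{poincare}), $\|S-\E S\|_{L^p}\le C_p\tau^{1/2}N^{1/p}$, and therefore
\begin{equation}\label{conc}
\mathbb P\big(|S(B_\tau U)-\E\,S(B_\tau U)|>\tau^{1/4}\big)\le C_pN\tau^{p/4}\qquad\text{for all }p\ge2 .
\end{equation}

\emph{Proof of Theorem~\ref{thm:main}.} By Lemma~\ref{lem:split}, $V_ND_NU$ has the law of $B_\tau\tilde U$, where $\tilde U=V'D_NU$ is independent of $B_\tau$. The matrix $\tilde U$ is conjugate to $D_N(UV')$, and $V'$ is independent of $D_N$. By Proposition~\ref{prop:flat}, $\tilde U$ is $N^{-\gamma_0/2}$-flat with probability $1-O(N^{-\infty})$. Condition on such a $\tilde U$, and apply Proposition~\ref{prop:bm} and (\ref{conc}). This gives the probability bound for any
\[
0<\gamma<\min\Big(\frac{\gamma_0}2,\ \frac12-\frac\kappa d,\ \frac\kappa{2d}\Big).
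\]
The almost sure statement follows from the Borel--Cantelli lemma, which needs no independence between different values of $N$. \qed

\emph{Proof of Corollary~\ref{cor}.} The matrix $W_N(\xi)$ is conjugate to $V_ND_NU$ with the deterministic $U=U_N\exp(i\sum\xi_rX_r/\hbar)$. Cover the ball $|\xi|\le N$ by a net of mesh $N^{-k-5}$, which has polynomially many points. By Theorem~\ref{thm:main} and Borel--Cantelli, the estimate holds almost surely at all points of the net, for all large $N$.

The map $\xi\mapsto W_N(\xi)$ has Lipschitz constant $O(N^2)$ for the metric $\Tr A^*A$, and $|\nabla s_\theta|\le CN^{3/2}m_\theta$ by (\ref{gradient}). For the first kind of statistic, $m_\theta\le N^{k-1}$. For the second, $|\nabla\log m_\theta|\le CN^{3/2}$. Moreover $\int m_\theta^2\,d\theta$ is a multiple of another statistic, so it is almost surely bounded on the nets. In both cases $S$ changes by $O(1/N)$ between a point of the ball and the nearest point of the net. This proves the uniform estimate.

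For the Gaussian average, note that $|S|\le C^N$ on all of ${\rm U}(N)$, while the region $|\xi|>N$ has weight $O(e^{-cN^2})$. \qed

\medskip
To summarize, the limits proposed in \cite{z}, and their analogues of every order, hold for almost every individual map of our family. Three questions are left open.
\begin{enumerate}
\item For a $C^\infty$ perturbation, the time $\tau$ of Lemma~\ref{lem:split} is $O(\hbar^\infty)$ and the method gives nothing. The conjecture of \cite{z} remains open for a prescribed smooth map, and for $d\le2$.
\item The Brownian part of the argument needs only $2\kappa<d$. The stronger condition (\ref{kappa}) comes from Proposition~\ref{prop:flat}, and we do not know whether it is necessary.
\item Lemma~\ref{lem:split} uses Weyl quantization and a drive that is white noise in time. It does not cover Toeplitz quantization, which damps the short waves, or Hamiltonians that are smooth in time.
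\end{enumerate}

\begin{thebibliography}{99}
\bibitem{bgs} O. Bohigas, M.-J. Giannoni and C. Schmit, Phys. Rev. Lett. {\bf52} (1984) 1.
\bibitem{berry} M. V. Berry, Proc. R. Soc. London A {\bf400} (1985) 229.
\bibitem{sr} M. Sieber and K. Richter, Physica Scripta {\bf T90} (2001) 128.
\bibitem{mhbha} S. M\"uller, S. Heusler, P. Braun, F. Haake and A. Altland, Phys. Rev. Lett. {\bf93} (2004) 014103.
\bibitem{z} M. R. Zirnbauer, Pair correlations of quantum chaotic maps from supersymmetry, in \emph{Supersymmetry and Trace Formulae: Chaos and Disorder} (Plenum, 1999).
\bibitem{rudnick} Z. Rudnick, GOE statistics on the moduli space of surfaces of large genus, Geom. Funct. Anal. {\bf33} (2023) 1581.
\bibitem{moy} J. Moy, Smooth spectral statistics of random perturbations of Schr\"odinger operators near Anosov energy levels, arXiv:2610.09869.
\bibitem{iv} M. Ingremeau and M. Vogel, Emergence of Gaussian fields in noisy quantum chaotic dynamics, preprint (2023).
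\bibitem{zworski} M. Zworski, \emph{Semiclassical Analysis} (AMS, 2012).
\bibitem{bdb} A. Bouzouina and S. De Bi\`evre, Commun. Math. Phys. {\bf178} (1996) 83.
\bibitem{kunita} H. Kunita, \emph{Stochastic Flows and Stochastic Differential Equations} (Cambridge University Press, 1990).
\bibitem{anosov} D. V. Anosov, Proc. Steklov Inst. Math. {\bf90} (1967).
\bibitem{bp} L. Barreira and Ya. Pesin, \emph{Nonuniform Hyperbolicity} (Cambridge University Press, 2007).
\bibitem{nz} S. Nonnenmacher and M. R. Zirnbauer, Det-Det correlations for quantum maps: dual pair and saddle-point analyses, J. Math. Phys. {\bf43} (2002) 2214.
\bibitem{aek} O. Ajanki, L. Erd\H os and T. Kr\"uger, Local spectral statistics of Gaussian matrices with correlated entries, J. Stat. Phys. {\bf163} (2016) 280.
\bibitem{bs} M. Sh. Birman and M. Z. Solomyak, Remarks on the spectral shift function, J. Soviet Math. {\bf3} (1975) 408.
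\bibitem{cgk} J.-M. Combes, F. Germinet and A. Klein, Generalized eigenvalue-counting estimates for the Anderson model, J. Stat. Phys. {\bf135} (2009) 201.
\bibitem{gg} S. Ghosh and L. Goldstein, Concentration of measures via size-biased couplings, Probab. Theory Relat. Fields {\bf149} (2011) 271.
\bibitem{joh} K. Johansson, Commun. Math. Phys. {\bf215} (2001) 683.
\bibitem{lsy} B. Landon, P. Sosoe and H.-T. Yau, Fixed energy universality of Dyson Brownian motion, Adv. Math. {\bf346} (2019) 1137.
\bibitem{cnv} T. Claeys, T. Neuschel and M. Venker, Boundaries of sine kernel universality for Gaussian perturbations of Hermitian matrices, arXiv:1712.08432.
\bibitem{ps} A. Pandey and P. Shukla, Eigenvalue correlations in the circular ensembles, J. Phys. A {\bf24} (1991) 3907.
\bibitem{klzf} M. Kieburg, S.-H. Li, J. Zhang and P. J. Forrester, Cyclic P\'olya ensembles on the unitary matrices and their spectral statistics, arXiv:2012.11993.
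\bibitem{bos} A. Borodin, G. Olshanski and E. Strahov, Giambelli compatible point processes, arXiv:math-ph/0505021.
\bibitem{asw} G. Akemann, E. Strahov and T. R. W\"urfel, Averages of products and ratios of characteristic polynomials in polynomial ensembles, arXiv:2003.08128.
\bibitem{guhr} T. Guhr, Transitions toward quantum chaos: with supersymmetry from Poisson to Gauss, Ann. Phys. {\bf250} (1996) 145.
\bibitem{biane} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. {\bf46} (1997) 705.
\end{thebibliography}

\end{document}
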